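\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}
\numberwithin{equation}{section}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\theoremstyle{remark}
\newtheorem{Rem}[Thm]{Remark}
\newtheorem{Exa}[Thm]{Example}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\A}{\mathcal A}
\newcommand{\D}{\mathcal D}
\newcommand{\K}{\mathcal K}
\newcommand{\Lie}{\mathcal L}
\newcommand{\db}{\bar\partial}
\newcommand{\ddb}{\partial\bar\partial}
\newcommand{\Om}{\Omega}
\newcommand{\eps}{\varepsilon}
\renewcommand{\phi}{\varphi}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Dom}{Dom}

\begin{document}
\title[Precise Sobolev estimates in $\C^2$]{Precise Sobolev estimates for pseudoconvex domains of $\C^2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

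\begin{abstract}
Let $\Om\subset\C^2$ be smooth, bounded and pseudoconvex. We prove that every complex curve $M\subset\partial\Om$ on which the D'Angelo form is not exact obstructs the Sobolev regularity of the $\db$-Neumann problem: the Neumann operator and the Bergman projection are unbounded on $W^s$ for $s\ge\kappa(M)$, a finite number computed on $M$. No symmetry is assumed, and nothing is assumed on the rest of the boundary. This is the converse to a theorem of Boas and Straube. When the points of infinite type form a lamination with boundary, such curves are the only obstruction. When they form a bordered curve $M$, the precise range of regularity is $s<\kappa(M)$. The method consists in comparing the Neumann operator, at high frequency, with the Green operator of a diffusion.
\newline
MSC: 32W05, 32A25, 32T27, 60H30
\end{abstract}
\maketitle

\section{Introduction}
On a smooth bounded pseudoconvex domain $\Om\subset\C^2$, the Bergman projection $P$ and the $\db$-Neumann operator $N$ on $(0,1)$-forms satisfy
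\begin{equation}\label{1.1}
\|Pf\|_s\lesssim\|f\|_s,\qquad \|Nf\|_s\lesssim\|f\|_s
\end{equation}
for small $s$, but not always for large $s$. Our subject is the optimal range of $s$. We call $\Om$ {\it exactly regular} when \eqref{1.1} holds for all $s\ge0$. Domains of finite type are exactly regular because they have subelliptic estimates. Their gain is bounded from above by means of complex curves \cite{C83} and from below by means of plurisubharmonic weights \cite{C87,CC08}, and for certain special domains the two bounds meet \cite{KZ08}. We carry out the same plan for \eqref{1.1} on the set $\Sigma$ of the points of infinite type.

The relevant invariant is the {\it D'Angelo form} $\omega$. This is a real $1$-form on $\partial\Om$ which is closed on every complex curve $M\subset\partial\Om$, and its class in $H^1(M)$ is intrinsic. Boas and Straube \cite{BS93} proved that $\Om$ is exactly regular if $\Sigma$ is such a curve and the class is zero. Levi flat sets $\Sigma$ were studied in \cite{SS03}. Further sufficient conditions, several of them in terms of the Diederich--Forn\ae ss index, are in \cite{K99,BC00,PZ14,HL20,LS}; see the survey \cite{S25}. In the opposite direction, Barrett \cite{B92} proved that \eqref{1.1} fails for large $s$ on the worm domains, where $\Sigma$ is an annulus with nonzero class, and Christ \cite{Ch96} proved that even $C^\infty$ regularity fails there. Related models are treated in \cite{B98,BSa12}. To our knowledge, irregularity has been proved only for such special domains, by using their symmetries and the explicit form of their boundary.

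We prove that a nonzero class is always an obstruction. Let $M\subset\partial\Om$ be a compact bordered complex curve and let $\phi$ be a multivalued primitive of $\omega$ on $M$. Denote by $\kappa(M)$ the least $c>0$ for which there is a function $\psi$ on $M$ with
\begin{equation}\label{1.2}
e^{c\phi}\psi\ \text{ harmonic},\qquad\psi>0\ \text{ in }M\setminus\partial M,\qquad\psi=0\ \text{ on }\partial M.
\end{equation}
This number is finite precisely when $\omega$ is not exact on $M$. According to Theorem~\ref{t1}, both estimates \eqref{1.1} fail for $s\ge\kappa(M)$, whatever the rest of $\partial\Om$ may be. For instance, suppose that $\partial\Om$ contains an annulus $\{1\le|\zeta|\le R\}$ on which $\omega$ has period $p\ne0$. The harmonic function $\Im\zeta^{\pm i\pi/\log R}$ shows that \eqref{1.1} fails for
\begin{equation}\label{1.3}
s\ge\frac{2\pi^2}{|p|\log R}.
\end{equation}
For the worm this is Barrett's number.

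Theorem~\ref{t2} gives a bound in the other direction by means of weights. When $\Sigma=M$ the two bounds meet: \eqref{1.1} holds {\it if and only if} $s<\kappa(M)$. More generally, let $\Sigma$ be a lamination with boundary, for example a Levi flat piece whose boundary is transversal to the leaves. Then $\Om$ is exactly regular {\it if and only if} $\omega$ is exact on every complex curve in $\partial\Om$ (Theorem~\ref{t3}). We do not characterize regularity for an arbitrary closed set $\Sigma$, and we do not prove that $C^\infty$ regularity fails.

As in \cite{B92}, we dilate in the direction normal to the curve. In our situation the dilated domains have no computable limit, and distant parts of $\partial\Om$ might cancel the singularity produced by $M$. The new point is that they cannot. At high frequency $N$ is the Green operator of a real diffusion, and in the limit every path of this diffusion gives a nonnegative contribution.

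\section{Precise Sobolev index for pseudoconvex domains of $\C^2$}
Let $\Om\subset\C^2$ be bounded and pseudoconvex, with $C^\infty$ boundary. We fix a defining function $\rho\in C^\infty(\C^2)$ which is constant outside a compact set and is twice the signed distance near $\partial\Om$. We put
\begin{gather*}
L=\rho_{z_2}\partial_{z_1}-\rho_{z_1}\partial_{z_2},\qquad X=\rho_{\bar z_1}\partial_{z_1}+\rho_{\bar z_2}\partial_{z_2},\\
\nu=X+\bar X,\qquad T=-i(X-\bar X),\qquad\lambda=\ddb\rho(L,\bar L),\qquad\alpha=\ddb\rho(L,\bar X).
\end{gather*}
Near $\partial\Om$ the frame $L,X$ is orthonormal, $L\rho=0$, $X\rho=1$ and $\dv L=0$. Identities which involve the frame are understood near $\partial\Om$. A direct computation gives
\begin{equation}\label{comm}
\begin{gathered}
{}[L,\bar L]=\lambda(X-\bar X)-\bar\alpha L+\alpha\bar L,\\
[L,\bar X]\equiv\alpha(X-\bar X),\quad[L,X]\equiv0,\quad[L,T]\equiv-\alpha T\qquad\text{mod }L,\bar L.
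\end{gathered}
\end{equation}
We call {\it horizontal} the real combinations of $\Re L$ and $\Im L$. Let $\eta$ be the $1$-form on $\partial\Om$ which vanishes on them and satisfies $\eta(T)=1$. The D'Angelo form is the Lie derivative $\omega=-\Lie_T\eta$; thus $\omega(L)=\alpha$ and $\omega(T)=0$.

Let $S=\{z\in\partial\Om:\lambda(z)=0\}$, so that $\Sigma\subset S$. We evaluate the identity $d\ddb\rho=0$ on $(X,L,\bar L)$. We also note that $T\lambda=0$ on $S$, because $\lambda\ge0$ on $\partial\Om$. This yields
\begin{equation}\label{onS}
\tfrac12\nu\lambda=X\lambda=L\bar\alpha-2|\alpha|^2\qquad\text{on }S.
\end{equation}
In particular $L\bar\alpha$ is real on $S$, that is, $d\omega(L,\bar L)=0$ on $S$, as in \cite{BS93}. From \eqref{comm} we also get, for any function $u$,
\begin{equation}\label{lap}
\ddb u(L,\bar L)=(\bar L-\bar\alpha)Lu=(L-\alpha)\bar Lu\qquad\text{on }S.
\end{equation}

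Complex curves are always nonsingular. A {\it bordered complex curve} is a compact connected smooth surface with boundary $M\subset\partial\Om$ whose tangent planes are complex. On $M$, \eqref{lap} is a multiple $\Delta_M$ of the Laplace--Beltrami operator. If $d\phi=\omega$ locally on $M$, the operator $\mathcal P_c=e^{-c\phi}\Delta_Me^{c\phi}$ is globally defined and its adjoint is $\mathcal P_{-c}$. The principal Dirichlet eigenvalue $\mu(c)$ of $-\mathcal P_c$ is therefore even in $c$. It is also continuous, and $\mu(0)>0$. In agreement with \eqref{1.2}, we define $\kappa(M)$ as the first positive zero of $\mu$, or $+\infty$ if there is none. We recall two facts (cf.\ \cite{P95}). If $\mu(c)>0$, the Dirichlet problem for $\mathcal P_c$ is solvable and obeys the maximum principle. If $\mu(c)=0$ and $0\le\psi\not\equiv0$, then $e^{t\mathcal P_c}\psi$ converges, as $t\to\infty$, to a positive multiple of the principal eigenfunction; here the semigroup has Dirichlet conditions.

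We write a $(0,1)$-form as $W=(v,b)$ when its coefficients are $W_j=vL^j+bX^j$. We give $\D=\Dom\db\cap\Dom\db^*$ its graph norm. The following facts are standard (cf.\ \cite{S10}). For $W\in\D$, the functions $b$ and $\rho W_j$ belong to $W^1_0$, and
\begin{equation}\label{basic}
\begin{gathered}
\db^*W=-Lv-Xb-b\dv X,\\
\sum_{j,k}\|\partial_{\bar z_k}W_j\|+\|Lv\|+\|b\|_1+\|\rho W\|_1\lesssim\|W\|_\D.
\end{gathered}
\end{equation}
Interior ellipticity and the subelliptic estimate at points of finite type \cite{K72} show that, for any continuous function $e$ which vanishes on $\Sigma$,
\begin{equation}\label{null}
W\rightharpoonup0\text{ in }\D\quad\Longrightarrow\quad\|b\|+\|eW\|\to0.
\end{equation}
The Neumann operator $N_2$ in top degree solves a Dirichlet problem, and gains two derivatives.

Finally, let $N_{(t)}$ and $P_{(t)}$ be the operators for the weight $e^{-t|z|^2}$. By Kohn's theorem (\cite{K73}; see \cite{BS90} and \cite[Chapter 5]{S10}), given $s\geq0$, the operators $P_{(t)}$, $\db^*_tN_{(t)}$ and $N_{(t)}\db$ are bounded on $W^s$ for large $t$. We fix such a value $t_0$ and put $\K=e^{-t_0|z|^2}N_{(t_0)}\db\,e^{t_0|z|^2}$. If $Py=0$, then
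\begin{equation}\label{K}
\db^*\K y=y,\qquad\|\K y\|_s+\|\db\K y\|_s\lesssim\|y\|_s.
\end{equation}
With $P_1=I-\db^*N_2\db$ we have, as in \cite{BS90},
$$
N=P_1\K(I-P)\db^*_{t_0}N_{(t_0)}P_1+\db^*N_2^2\db.
$$
So $N$ is bounded on $W^s$ whenever $P$ is. It thus suffices to prove negative results for $N$ and positive results for $P$.

\begin{Thm}\label{t1}
Let $\Om\subset\C^2$ be a smooth bounded pseudoconvex domain and let $M\subset\partial\Om$ be a bordered complex curve on which $\omega$ is not exact. Then $\kappa(M)<\infty$, and neither $N$ nor $P$ is bounded on $W^s$ for any $s\ge\kappa(M)$.
\end{Thm}

\begin{proof}
If $\mu(c)>0$, there is a positive solution of $\mathcal P_cu=0$. Then $e^{c\phi}u$ is a positive harmonic function on the universal cover of $M$, and along a loop it is multiplied by $\exp(c\oint\omega)$. Harnack's inequality along a loop with nonzero period bounds $|c|$. Thus $\kappa(M)<\infty$. By interpolation with $L^2$, it suffices to prove that $N$ is unbounded on $W^s$ for $s=\kappa(M)$.

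\smallskip
{\it The test forms.} Let $D$ be a small disc in the interior of $M$. Choose a real function $\tau$ with $\tau=0$ and $d\tau=2\Im\partial\rho$ along $D$. We complete $w=\rho+i\tau$ to smooth coordinates $(y,w)$ in a neighborhood of $D$ in $\C^2$. In this chart
$$
D=\{w=0\},\qquad\Om=\{\Re w<0\},\qquad dw=2\partial\rho\ \text{ along }D.
$$
We fix $\psi\in C_c^\infty(D)$ with $0\le\psi\not\equiv0$, a cut off $\chi(w)$ equal to $1$ near $0$, and an integer $k>s$ divisible by $4$. Let $G_0\in C_c^\infty(\{\Re w<0\})$ be real, radial about $-1$ and of integral $1$, and let $G=\partial_\tau^kG_0$. We define
$$
f_\eps=\eps^{-1}\psi(y)\chi(w)(1-w/\eps)^{-2},\qquad g_\eps=\eps^{-1}\psi(y)G(w/\eps),
$$
and we identify these functions with the forms $(f_\eps,0)$ and $(g_\eps,0)$. Since $\bar Xw=O(|w|)$, we have
\begin{equation}\label{test}
\|f_\eps\|+\|\bar Xf_\eps\|+\|g_\eps\|\lesssim1,\qquad\|f_\eps\|_k\lesssim\eps^{-k},\qquad\|g_\eps\|_{(W^k)^*}\lesssim\eps^k.
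\end{equation}
The last bound comes from $k$ integrations by parts in $\tau$. Moreover $f_\eps\to0$ weakly in $L^2$, and in $C^\infty$ on compact subsets of $\Om$. By the mean value property, for $a>0$,
\begin{equation}\label{kernel}
K(a):=\int(1-aw)^{-2}G(w)\,dA(w)=\frac{(k+1)!\,a^k}{(1+a)^{k+2}}>0.
\end{equation}

\smallskip
{\it The diffusion.} Let $\lambda_0\in C_c^\infty(\C^2)$ be nonnegative, equal to $\lambda$ on $\partial\Om$, and constant along the normals near $\partial\Om$. Let $p\ge0$ be smooth, constant outside a compact set, and with zero set $S$. We put
$$
Z=L+\rho\alpha X=Z_1+iZ_2,\qquad Z_0=\tfrac12(\bar\alpha Z+\alpha\bar Z)-\tfrac12\lambda_0\nu,
$$
where $Z_1$ and $Z_2$ are real. For a large parameter $R$ we consider the real operator
\begin{equation}\label{A}
\begin{split}
\A&=\tfrac12\big(\bar Z(Z+\alpha)+Z(\bar Z+\bar\alpha)\big)-\tfrac12\lambda_0\nu-Rp\\
&=Z_1^2+Z_2^2+Z_0+\Re(\bar Z\alpha)-Rp.
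\end{split}
\end{equation}
The Stratonovich equation
$$
dx_t=\sqrt2\,Z_1\circ dB^1_t+\sqrt2\,Z_2\circ dB^2_t+Z_0\,dt
$$
defines a flow $x_t=\Phi_t(x)$ of smooth diffeomorphisms of $\C^2$. The Feynman--Kac formula reads
$$
e^{t\A}f(x)=\E\big[m_t\,f(\Phi_t(x))\big],\qquad m_t=\exp\int_0^t\big(\Re(\bar Z\alpha)-Rp\big)(x_{t'})\,dt'.
$$
The operator $\A^*$ has the same form, and both semigroups preserve $C^\infty_c(\C^2)$. For these facts, and for It\^o's formula for forms, see \cite{Ku90}.

We need two properties of the flow. First, $Z_1\rho$ and $Z_2\rho$ are multiples of $\rho$, and $Z_0\rho$ is a multiple of $\rho$ minus $\lambda_0|\partial\rho|^2$. Solving the linear equation for $\rho(x_t)$, we get
$$
\rho(x_t)=A_t\Big(\rho(x_0)-\int_0^tA_{t'}^{-1}(\lambda_0|\partial\rho|^2)(x_{t'})\,dt'\Big)\qquad\text{with }A_t>0.
$$
Hence $\Phi_t(\Om)\subset\Om$. Also, if $x_0$ and $x_t$ are both in $\partial\Om$, then the whole path between them lies in $S$.

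Second, Cartan's formula gives $\Lie_Z\partial\rho=\alpha\,\partial\rho$ and $\Lie_{\bar Z}\partial\rho=\bar\alpha\,\partial\rho$ at the points of $S$. Since $\lambda_0$ and $d\lambda_0$ vanish on $S$, it follows that $\Lie_{Z_j}\partial\rho=\omega(Z_j)\partial\rho$ there, for $j=0,1,2$. By It\^o's formula, up to the first exit of the path from $S$,
\begin{equation}\label{dil}
(\Phi_t^*\partial\rho)_{x_0}=a_t\,(\partial\rho)_{x_0},\qquad a_t=\exp\int_0^t\omega\circ dx>0.
\end{equation}

\smallskip
{\it The limit.} Let $J(y)\,dy\,dA(w)$ be the Lebesgue measure along $D$. We claim that, for every $r>0$,
\begin{equation}\label{limit}
\lim_{\eps\to0}(Nf_\eps,g_{r\eps})=I(r):=\int_0^\infty I_t(r)\,dt,
\end{equation}
where, for paths starting at $y$,
$$
I_t(r)=r\int_D\E\big[\mathbf 1_{\{x_t\in D\}}\,m_t\,\psi(x_t)\,K(ra_t)\big]\psi(y)J(y)\,dy\ \ge0.
$$
Only paths contained in $S$ occur here, so $I_t$ does not depend on $R$.

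We first compute the limit of $(e^{t\A}f_\eps,g_{r\eps})$, making the substitution $x=(y,r\eps w)$. The functions $\eps f_\eps$ are uniformly bounded on $\Om$. If $\Phi_t(y)\notin D$, then $\eps f_\eps(\Phi_t(x))\to0$. If $\Phi_t(y)\in D$, the path lies in $S$. Then \eqref{dil} and the identity $dw=2\partial\rho$ show that the $w$-coordinate of $\Phi_t(x)$ is $a_tr\eps w+o(\eps)$. Thus
$$
\eps f_\eps(\Phi_t(x))\to\psi(x_t)(1-ra_tw)^{-2}.
$$
By dominated convergence and \eqref{kernel},
\begin{equation}\label{limt}
(e^{t\A}f_\eps,g_{r\eps})\to I_t(r),
\end{equation}
boundedly for $t$ in bounded intervals.

To pass from $\A$ to $N$ we use Lemmas~\ref{l1} and \ref{l2}, which are given after this proof. Write $g=g_{r\eps}$. The real function $e^{t\A^*}g$ is smooth, and it vanishes outside $\Om$ because $\Phi_t(\Om)\subset\Om$. Lemma~\ref{l1} gives $\|e^{t\A^*}g\|\le e^{-ct}\|g\|$. For $t_1>0$ put
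$$
\theta=\int_0^{t_1}e^{t\A^*}g\,dt,\qquad\text{so that}\qquad-\A^*\theta=g-e^{t_1\A^*}g.
$$
Again by Lemma~\ref{l1}, we have $\|\theta\|+\|Z\theta\|\lesssim1$ and $(p\theta,\theta)\lesssim1/R$. A continuous function $e$ which vanishes on $S$ satisfies $|e|^2\le\delta+C_\delta p$ on $\bar\Om$, for any $\delta>0$. Hence $\|e\theta\|\to0$ as $R\to\infty$, uniformly in $\eps$ and $t_1$. Lemma~\ref{l2} now yields
$$
\limsup_{\eps\to0}\Big|(Nf_\eps,g_{r\eps})-\int_0^{t_1}(e^{t\A}f_\eps,g_{r\eps})\,dt\Big|\le Ce^{-ct_1}+\delta(R),
$$
where $\delta(R)\to0$ as $R\to\infty$. We insert \eqref{limt} and let $R$ and $t_1$ tend to infinity. This proves \eqref{limit}.

\smallskip
{\it The conclusion.} Suppose that $N$ is bounded on $W^s$. Put $\eps_j=2^{-j}\eps$. We have $W^s=(L^2,W^k)_{s/k,2}$, and likewise for the dual spaces. So \eqref{test} and the $J$-method of interpolation \cite[Chapter 3]{BL76} give
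$$
\Big\|\sum_{i=1}^n\eps_i^sf_{\eps_i}\Big\|_s^2\lesssim n,\qquad\Big\|\sum_{j=1}^n\eps_j^{-s}g_{\eps_j}\Big\|_{(W^s)^*}^2\lesssim n,
$$
uniformly in $n$ and $\eps$. We apply $N$ to the first sum, pair with the second, and let $\eps\to0$. By \eqref{limit},
$$
\sum_{i,j=1}^n2^{-(i-j)s}I(2^{i-j})\lesssim n.
$$
All terms are nonnegative. Dividing by $n$ and letting $n\to\infty$, we get $\sum_{l\in\mathbb Z}2^{-ls}I(2^l)<\infty$. On the other hand $\sum_l2^{l(1-s)}K(2^la)\gtrsim a^{s-1}$, as is seen from the single term with $1\le2^la<2$. Therefore
\begin{equation}\label{finite}
\int_0^\infty\!\!\int_D\E\big[\mathbf 1_{\{x_t\in D\}}\,m_t\,a_t^{s-1}\psi(x_t)\big]\psi(y)J(y)\,dy\,dt<\infty.
\end{equation}

The fields $Z_j$ are tangent to $M$, so a path which starts in $D$ stays in $M$ until it hits $\partial M$. In \eqref{finite} we keep only the paths which have not hit $\partial M$ by the time $t$. By \eqref{lap}, the restriction of $\A$ to $M$ is $\bar L(L+\alpha)=\mathcal P_1$. Also, $\log a_t$ is the increment of $\phi$ along the path. The contribution of these paths to the expectation is thus $e^{t\mathcal P_s}\psi(y)$. Since $\mu(s)=0$, this has a positive limit as $t\to\infty$, which contradicts \eqref{finite}.
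\end{proof}

We now prove the two lemmas. In both, $\theta$ is a real function in $C^\infty(\C^2)$ which vanishes outside $\Om$. The letters $e$, $e_j$ denote continuous functions which vanish on $S$ and do not depend on $R$, $\eps$ or $\theta$.

\begin{Lem}\label{l1}
There is $c>0$ such that, for all large $R$,
$$
-(\A\theta,\theta)\ge c\big(\|\theta\|^2+\|Z\theta\|^2\big)+\tfrac R2(p\theta,\theta).
$$
\end{Lem}

\begin{proof}
On $S$ we have $\dv Z=\alpha$ and $\dv(\lambda_0\nu)=0$. Integrating by parts in \eqref{A}, we obtain
$$
-(\A\theta,\theta)=\|(Z+\alpha)\theta\|^2+\Re\big((Z+\alpha)\theta,e_1\theta\big)+(e_2\theta,\theta)+R(p\theta,\theta).
$$
By \eqref{lap}, $(Z-\alpha)\bar Z|z|^2=1$ on $S$. Another integration by parts thus gives
$$
2\Re\big((Z+\alpha)\theta,(Z|z|^2)\theta\big)=\Re\int(\bar Z|z|^2)(Z+2\alpha)(\theta^2)=-\int(1+e_3)\theta^2.
$$
Hence $\|\theta\|\lesssim\|(Z+\alpha)\theta\|+\|e_3\theta\|$. Since $|e_j|^2\le\delta+C_\delta p$, the terms containing the $e_j$ are absorbed when $R$ is large.
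\end{proof}

\begin{Lem}\label{l2}
Write $Nf_\eps=(v,b)$. For fixed $R$ and $\eps\to0$, we have, uniformly in $\theta$,
$$
\big|(v,\A^*\theta)+(f_\eps,\theta)\big|\le o(1)\big(\|\theta\|+\|Z\theta\|\big)+\sum_j\|e_j\theta\|,
$$
where the sum is finite.
\end{Lem}

\begin{proof}
By approximation in $C^2$ we may assume that $\theta\in C_c^\infty(\Om)$. Put $V=Nf_\eps$ and $u=\db^*V$. For functions, $O(1)$ and $o(1)$ refer to the norm of $L^2(\Om)$. We have $V\rightharpoonup0$ in $\D$ and $\Delta V=-4f_\eps$. So $V\to0$ in $C^\infty$ on compact subsets of $\Om$, and it suffices to compute near $\partial\Om$.

By \eqref{test}, the form $f_\eps$ satisfies $\db f_\eps=O(1)$. Thus $\db V=N_2\db f_\eps$ is bounded in $W^2$ and tends to $0$ in $W^1$. The equation $\db u+\db^*\db V=f_\eps$ then gives $\bar Lu=f_\eps+o(1)$ and $\bar Xu=o(1)$. Hence
\begin{equation}\label{Zu}
\bar Zu=f_\eps+o(1).
\end{equation}

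We now determine the normal component $b=\sum_j\rho_{z_j}V_j$. We use $\partial_{z_k}=\bar L^kL+\bar X^kX$. By \eqref{basic}, among the first derivatives of $v$ and $b$ only $Xv$ can fail to be $O(1)$, and $\rho Xv=O(1)$. It follows that
\begin{gather*}
\tfrac14\Delta b=\sum_{j,k}\rho_{z_j\bar z_k}\partial_{z_k}V_j+O(1)=\alpha Xv+O(1),\\
\tfrac14\Delta(\rho\alpha v)=\alpha\sum_k\rho_{\bar z_k}\partial_{z_k}v+O(1)=\alpha Xv+O(1).
\end{gather*}
So $b-\rho\alpha v\in W^1_0$ is bounded in $W^2$, and tends to $0$ in $W^1$. Then \eqref{basic} and \eqref{null} give $u=-(Z+\alpha)v+o(1)$. Together with \eqref{Zu}, this yields
\begin{equation}\label{weak}
\big|(\bar Z(Z+\alpha)v+f_\eps,\theta)\big|\le o(1)\big(\|\theta\|+\|Z\theta\|\big).
\end{equation}

It remains to compare $\bar Z(Z+\alpha)$ with $\A$. Consider the purely imaginary field $[Z,\bar Z]+\bar\alpha Z-\alpha\bar Z$. By \eqref{comm}, its coefficients along $L$ and $\bar L$ are $O(\rho)$, and its coefficient along $X$ is
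$$
\lambda+\rho\big(2|\alpha|^2-\bar L\alpha\big)+O(\rho^2).
$$
By \eqref{onS}, this equals $\lambda_0+\rho e$. Therefore, for some smooth function $h$,
$$
\bar Z(Z+\alpha)=\A+Rp+\lambda_0\bar X+i\Im(\bar Z\alpha)-\tfrac\rho2\big(eX-\bar e\bar X+hL-\bar h\bar L\big).
$$
We apply this identity to $v$. By \eqref{null}, $Rpv=o(1)$. Each of the terms which follow $Rpv$ is the product of a function vanishing on $S$ and one of $v$, $\bar Xv$, $\rho Xv$, $Lv$, $\bar Lv$. These are all $O(1)$, so the lemma follows from \eqref{weak}.
\end{proof}

We turn to the bound in the other direction. It is obtained from a weight whose Levi form dominates the D'Angelo form. The commutator computation goes back to \cite{BS93,Ch96}, and the use of weights with self-bounded gradient to \cite{BC00}. The feature we need is that no constant is lost.

\begin{Thm}\label{t2}
Let $\Om\subset\C^2$ be a smooth bounded pseudoconvex domain and let $s>0$. Assume that there are real functions $g,h\in C^\infty(\bar\Om)$ such that
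\begin{equation}\label{weight}
\ddb g(L,\bar L)-|Lg|^2>|s\alpha-Lh|^2\qquad\text{on }\Sigma.
\end{equation}
Then $P$ and $N$ are bounded on $W^s$.
\end{Thm}

\begin{proof}
Consider the closed subspaces $A^s=\{H\in W^s:\db H=0\}$ and $Y^s=\{y\in W^s:Py=0\}$ of $W^s$. For $t\ge0$ define
$$
J_t:A^s\times Y^s\to W^s,\qquad J_t(H,y)=H+e^{t|z|^2}y.
$$
The two summands are orthogonal for the weight $e^{-t|z|^2}$, so $J_t$ is injective. By Kohn's theorem, it is onto for large $t$. We shall prove that each $J_t$ is bounded below. Since $J_t$ is norm continuous in $t$, it will follow that $J_0$ is onto, which means that $P$ is bounded on $W^s$.

Fix $t$. If $J_t$ is not bounded below, there is a sequence $(H,y)$ of norm $1$ with $J_t(H,y)\to0$; we omit the index. By injectivity, it is weakly null. To reach a contradiction, it suffices to show that $H\to0$ in $W^s$.

We identify a collar of $\partial\Om$ with a product by means of the normal lines, and we let $\Lambda=(1+\Delta_{\partial\Om})^{1/2}$ act on each level surface of $\rho$. This operator commutes with $\rho$ and $\nu$, so the commutators of $\Lambda^s$ with the frame are tangential operators of order $s$. Let $\chi=\chi(\rho)$ be a cut off supported in the collar and equal to $1$ near $\partial\Om$. Since $H$ is harmonic, $\|H\|_s\lesssim\|\Lambda^s\chi H\|+\|H\|$ (cf.\ \cite[Theorem B.2.9]{H85}). We put
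$$
E_\pm=e^{h\pm t|z|^2/2}\Lambda^s,\qquad\beta=s\alpha-Lh,\qquad\gamma=\tfrac t2L|z|^2.
$$
We have to prove that $U:=E_-(\chi H)$ tends to $0$ in $L^2$. For $W=(v,b)\in\D$ we define
$$
D_\pm W=\db^*W+(\gamma\mp\beta)v.
$$

We first show that
\begin{equation}\label{orth}
(U,D_-W)\to0\qquad\text{whenever }W\rightharpoonup0\text{ in }\D.
\end{equation}
Since $\bar XH=0$, the function $\bar XU$ is bounded in $L^2$. Hence $(U,Xb)\to0$ by \eqref{null}. Since $\bar L(\chi H)=0$, Lemma~\ref{l3} below gives
$$
-(U,(L-\gamma-\beta)v)=((\bar L+\bar\gamma+\bar\beta)U,v)=-(R_2U,v)\to0.
$$
In view of \eqref{basic}, this proves \eqref{orth}.

Next we represent $U$ by means of $D_+$. Write $\chi\K y=(v_0,b_0)$. By \eqref{K}, the Laplacian of $\K y$ is bounded in $W^{s-1}$. So $\K y$ is bounded in $W^{s+1}_{\rm loc}$, and $b_0\in W^1_0$ is bounded in $W^{s+1}$. Hence $b_0\to0$ and $\db^*(\chi\K y)-\chi y\to0$ in $W^s$. Also, $Lv_0$ and $\bar Xv_0$ are bounded in $W^s$. It follows that $W^0=(E_+v_0,E_+b_0)$ is weakly null in $\D$. By Lemma~\ref{l3}, and since $H+e^{t|z|^2}y\to0$ in $W^s$,
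$$
D_+W^0=E_+(\chi y)+o(1)=-U+o(1).
$$

Let $A=\db(g+\frac t2|z|^2)$, and correct $W^0$ to
$$
W=W^0-\db^*N_2(\db W^0+A\wedge W^0)=(v,b).
$$
The correction is bounded in $W^1$, tends to $0$ in $L^2$, and belongs to $\ker\db^*$. Thus $W\rightharpoonup0$ in $\D$, and
$$
\db W+A\wedge W=o(1),\qquad D_+W=-U+o(1).
$$
We apply H\"ormander's inequality with the weight $2g+t|z|^2$ to the form $e^{g+t|z|^2/2}W$. Putting $F=\db^*W+(\gamma+Lg)v$ and using \eqref{null}, we get
\begin{equation}\label{horm}
\|F\|^2\ge2\int\ddb g(L,\bar L)|v|^2-o(1).
\end{equation}

Now $D_\pm W=F-(Lg\pm\beta)v$. We use the identity
$$
2\Re(F-a_1,F-a_2)=\|F\|^2+\|F-a_1-a_2\|^2-\|a_1\|^2-\|a_2\|^2,
$$
which gives
\begin{equation}\label{coer}
2\Re(D_+W,D_-W)\ge\|F\|^2-2\int\big(|Lg|^2+|\beta|^2\big)|v|^2.
\end{equation}
The left side tends to $0$ by \eqref{orth}. By \eqref{horm}, \eqref{weight} and \eqref{null}, the right side is at least $c\|v\|^2-o(1)$ for some $c>0$. Hence $v\to0$, and then $F\to0$ by \eqref{coer}. So $D_+W\to0$, that is, $U\to0$.
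\end{proof}

\begin{Lem}\label{l3}
Let $\ell\in C^\infty(\bar\Om)$ be real and let $E=e^\ell\Lambda^s$. Then
$$
EL=(L+s\alpha-L\ell+R_1)E,\qquad E\bar L=(\bar L+s\bar\alpha-\bar L\ell+R_2)E,
$$
where $R_1$ and $R_2$ are tangential operators of order $0$ with the following property. If $(v,b)\rightharpoonup0$ in $\D$, then $R_jv$ and $R_j^*v$ tend to $0$ in $L^2$ on every smaller collar.
\end{Lem}

\begin{proof}
Call {\it characteristic} the covectors of $\partial\Om$ which annihilate $L$ and $\bar L$, and denote principal symbols by $\sigma$. The function $\sigma(\Lambda)^2$ is a combination of $|\sigma(T)|^2$ and $|\sigma(L)|^2$ with constant coefficients. By \eqref{comm}, the symbol of $[L,\Lambda^s]\Lambda^{-s}$ at a characteristic covector is therefore $s\,\sigma([L,T])/\sigma(T)=-s\alpha$. The same holds for $\bar L$, with $\bar\alpha$ in place of $\alpha$. Thus the symbols of $R_j$ and $R_j^*$ vanish at the characteristic covectors. Each of these operators then has the form
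$$
Q_1L+Q_2\bar L+Q_3+Q_4\rho,
$$
where $Q_1,Q_2,Q_3$ are tangential of order $-1$ and $Q_4$ is tangential of order $0$.

We have $\rho v\to0$ by \eqref{null}. Since $\nu v=2\bar Xv+iTv$, an operator of order $-1$ takes $v$ to a bounded sequence in $W^1$, and this sequence tends to $0$ in $L^2$. This applies to $Q_3$ and to $Q_1^*Q_1L$. As $Lv$ is bounded, $\|Q_1Lv\|^2=(Lv,Q_1^*Q_1Lv)\to0$. The term $Q_2\bar Lv$ is treated in the same way.
\end{proof}

\begin{Rem}\label{rem}
Take $g=\delta|z|^2$ with $\delta$ small. Then \eqref{weight} can be satisfied for every $s$ if $\inf_h\sup_\Sigma|\alpha-Lh|=0$. This sufficient condition for exact regularity is essentially that of Harrington and Liu \cite{HL20}.
\end{Rem}

The last theorem puts the two bounds together. We say that $\Sigma$ is a {\it lamination with boundary} if there is a real $q\in C^\infty(\partial\Om)$ with the following properties:
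\begin{itemize}
\item $\Sigma$ is the closure of $\Sigma\cap\{q>0\}$;
\item every point of $\Sigma\cap\{q>0\}$ lies on a complex curve contained in $\partial\Om$;
\item $Lq\ne0$ on $\Sigma\cap\{q=0\}$.
\end{itemize}
Examples are bordered complex curves, Levi flat pieces whose boundary is transversal to the leaves, and closed unions of leaves of such pieces.

\begin{Thm}\label{t3}
Let $\Om\subset\C^2$ be a smooth bounded pseudoconvex domain.

{\rm(i)} If $\Sigma$ is a disjoint union of bordered complex curves $M_1,\dots,M_l$, then each of $P$ and $N$ is bounded on $W^s$, $s\ge0$, if and only if $s<\min_j\kappa(M_j)$.

{\rm(ii)} If $\Sigma$ is a lamination with boundary, the following are equivalent:
\begin{itemize}
\item[(a)] $P$ is bounded on $W^s$ for all $s\ge0$;
\item[(b)] $N$ is bounded on $W^s$ for all $s\ge0$;
\item[(c)] $\omega$ is exact on every bordered complex curve in $\partial\Om$;
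\item[(d)] $\inf_h\sup_\Sigma|\alpha-Lh|=0$, where $h$ ranges over the real smooth functions.
\end{itemize}
\end{Thm}

\begin{proof}
(i) If $\omega$ is exact on $M_j$, then $\mathcal P_c$ is conjugate to $\Delta_{M_j}$ and $\kappa(M_j)=\infty$. So the necessity follows from Theorem~\ref{t1}. Conversely, let $0<s<\kappa(M)$ for $M=M_j$. Since $\mu(\pm s)>0$, there are smooth positive functions $u_\pm$ on $M$ with $\mathcal P_{\pm s}u_\pm=-1$ and $u_\pm=1$ on $\partial M$. Put
$$
g=-\tfrac12\log(u_+u_-),\qquad h=\tfrac12\log(u_-/u_+).
$$
The functions $e^{\pm s\phi}u_\pm=\exp(-g\pm(s\phi-h))$ are strictly superharmonic, that is,
$$
-\Delta_Mg\pm\Delta_M(s\phi-h)+|-Lg\pm(s\alpha-Lh)|^2<0.
$$
The sum of these two inequalities is \eqref{weight} on $M$. We extend $g$ and $h$ from the curves $M_j$ to $\bar\Om$ and apply Theorem~\ref{t2}.

\smallskip
(ii) We know that (a) implies (b). Theorem~\ref{t1} shows that (b) implies (c), and Remark~\ref{rem} shows that (d) implies (a). To prove that (c) implies (d), we adapt two classical devices of dynamics: Pliss' lemma together with the closing of contracting orbits, and the construction of subsolutions from minimal costs.

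Paths are Lipschitz and $|\gamma|$ denotes length. A horizontal path which starts on a complex curve in $\partial\Om$ remains on it for a short time, by uniqueness for ordinary differential equations. This has two consequences. A horizontal path which starts in $\Sigma$ and stays in $\{q>0\}$ stays in $\Sigma$. Also, the complex curves in $\partial\Om$ fit together into injectively immersed Riemann surfaces, so a horizontal loop in $\Sigma\cap\{q>0\}$ is contained in a bordered complex curve.

We claim that for every $\eps>0$ there is $C_\eps$ such that
\begin{equation}\label{paths}
\Big|\int_\gamma\omega\Big|\le\eps|\gamma|+C_\eps\qquad\text{for all horizontal paths $\gamma$ in $\Sigma$.}
\end{equation}
Consider the forward flow of the horizontal field $\Re\big((\bar Lq)L\big)$. It preserves $\Sigma\cap\{q>0\}$, and hence $\Sigma$. At time $1$ it maps $\Sigma$ into $\{q\ge2\delta\}$ for some $\delta>0$. Since $\Sigma\subset S$, it takes horizontal paths in $\Sigma$ to horizontal paths. Lengths change by a bounded factor. Since $d\omega(L,\bar L)=0$ on $S$, Stokes' formula shows that $\int\omega$ changes by a bounded amount. So it suffices to prove \eqref{paths} for paths in $\Sigma\cap\{q\ge2\delta\}$.

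Suppose that this fails for some $\eps$. Reversing orientation if necessary, we find paths, parametrized by arc length, for which $\Psi(t)=\int_{\gamma|[0,t]}\omega+\eps t$ has arbitrarily large negative final value. Let $C_0$ be a common Lipschitz constant of the functions $\Psi$, and let $t_j$ be the last time at which $\Psi=-jC_0$. Then $t_{j+1}-t_j\ge1$, and
\begin{equation}\label{pliss}
\int_{\gamma|[t_j,t]}\omega\le-\eps(t-t_j)\qquad\text{for }t\ge t_j.
\end{equation}
Given $\delta'>0$, by compactness one of the paths has $\dist(\gamma(t_i),\gamma(t_j))<\delta'$ for some $i<j$. We close $\gamma|[t_i,t_j]$ by an arc of length at most $\delta'$ and obtain a loop $\hat\gamma$.

Put $\Gamma(t,\sigma)=\exp(\sigma T)\hat\gamma(t)$. A lift $t\mapsto\Gamma(t,\sigma(t))$ is horizontal exactly when
$$
\dot\sigma=F(t,\sigma):=-\eta(\partial_t\Gamma).
$$
Since $\omega=-\Lie_T\eta$, we have $\partial_\sigma F=\omega(\partial_t\Gamma)$. Since $\omega(T)=0$, the derivative of the return map $\Pi$ of this equation is $\exp\int\omega$, where the integral is taken along the lift.

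On $[t_i,t_j]$ we have $F(t,0)=0$ and $\partial_\sigma F\le\omega(\dot\gamma)+C|\sigma|$. Choose $\sigma_0>0$ with $C\sigma_0\le\eps/2$. By \eqref{pliss}, a solution with $|\sigma(t_i)|\le\sigma_0$ satisfies $|\sigma(t)|\le\sigma_0e^{-\eps(t-t_i)/2}$. Moreover $\partial\sigma(t_j)/\partial\sigma(t_i)\le e^{-\eps/2}$. The closing arc changes $\sigma$, and the logarithm of this derivative, by $O(\delta')$. We take first $\sigma_0$ and then $\delta'$ small. Then $\Pi$ is a contraction of $[-\sigma_0,\sigma_0]$, and all the lifts stay in $\{q>\delta\}$.

The lift which starts at $\sigma=0$ starts in $\Sigma$. So it lies in $\Sigma$, and so do its successive continuations. These converge to a horizontal loop in $\Sigma\cap\{q>0\}$, which corresponds to the fixed point of $\Pi$. Along this loop $\exp\oint\omega=\Pi'<1$. This contradicts (c) and proves \eqref{paths}.

Finally we construct $h$. On the tangent bundle of $\partial\Om$ consider the cost
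$$
c_R(x,\xi)=\big(\eps+R\dist(x,\Sigma)\big)|\xi|+R|\eta(\xi)|-\omega(\xi).
$$
We claim that every loop has nonnegative cost when $R$ is large. Otherwise, fix $\ell>2C_{\eps/2}/\eps$. Running repeatedly through loops of negative cost, we find arcs of length $\ell$ and negative cost for a sequence $R\to\infty$. A subsequence of these arcs converges to a horizontal path in $\Sigma$ with length at most $\ell$ and with $\int\omega\ge\eps\ell$. This contradicts \eqref{paths} for $\eps/2$.

For such an $R$, let $h_0(x)$ be the infimum of the costs of the paths from a fixed base point to $x$. Then $h_0$ is finite and Lipschitz, and $dh_0(\xi)\le c_R(x,\xi)$ almost everywhere. By regularization we obtain a smooth $h_1$ with $dh_1(\xi)\le c_R(x,\xi)+\eps|\xi|$. We apply this to $\pm\xi$, for $\xi$ horizontal at a point of $\Sigma$. It gives $|\omega(\xi)+dh_1(\xi)|\le2\eps|\xi|$, which proves (d).
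\end{proof}

\begin{Exa}
Let $D\subset\C$ be a smooth bounded domain, and let $u$ be nonconstant and harmonic near $\bar D$, with local conjugate $u^*$. Let $\chi=0$ on $\bar D$ and $\chi=Ce^{-1/\dist(\cdot,D)}$ outside, where $C$ is large. Consider the following generalized worm (cf.\ \cite{ADF23}), which in general has no circular symmetry:
$$
|z_1-e^{iu(z_2)}|^2<1-\chi(z_2).
$$
With $F=u+iu^*$, a local defining function is
$$
|z_1e^{-iF/2}|^2-2\Re(z_1e^{-iF})+\chi e^{u^*}.
$$
It is plurisubharmonic, and strictly so where $\chi>0$. Over $\bar D$ the Levi form is comparable to $|z_1F'(z_2)|^2$. Hence $\Sigma=\{0\}\times\bar D$, and $\omega=-du^*$ on $\Sigma$ up to an exact form.

By Theorem~\ref{t3}, this domain is exactly regular if and only if $u^*$ is single valued. Suppose, for instance, that $D=\{|u|<a\}$, of any connectivity. The harmonic function $e^{-cu^*}\cos(cu)$ shows that $\kappa(\Sigma)=\pi/(2a)$, so \eqref{1.1} holds precisely for $s<\pi/(2a)$.
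\end{Exa}

\end{document}
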